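\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm, enumitem}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thma}{Non-hyperbolicity Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cT}{\mathcal{T}}

\title[Renormalization in the Morse--Smale H\'enon Family]{Renormalization in the Morse--Smale H\'enon Family: Complex Tangencies and Infinitely Many Sinks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Lyubich and Martens \cite{LM} showed that Morse--Smale maps are dense among strongly dissipative real H\'enon maps of zero entropy. They asked whether these maps are hyperbolic on $\C^2$, and to what extent their real dynamics determines their complex dynamics. We answer both questions. Near every point of the Feigenbaum curve, there are real Morse--Smale H\'enon maps with infinitely many sinks in $\C^2$, and a single Morse--Smale component contains uncountably many complex conjugacy classes. The proof rests on the scale matching that leads to non-rigidity in \cite{dCLM} and \cite{Y}.
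\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

For a real member of the {\it quadratic family}
\[
P_c(z)=z^2+c,
\]
the real dynamics decides whether the complex dynamics is hyperbolic. If $P_c$ has an attracting cycle on the real line, then this cycle attracts the only critical point, and $P_c$ is hyperbolic on $\C$. In this paper, we study the same question for the {\it H\'enon family}
\[
H_\lambda(x,y)=(x^2+c-by,\,x), \qquad \lambda=(c,b), \quad b\neq 0.
\]
The map $H_\lambda$ is an automorphism of $\C^2$ with Jacobian $b$. If $\lambda$ is real, it also acts on $\R^2$. We call a real parameter $\lambda$ {\it Morse--Smale} if the non-wandering set of $H_\lambda|_{\R^2}$ consists of finitely many hyperbolic periodic points, whose stable and unstable manifolds in $\R^2$ meet transversally. A connected component of the set of such parameters is a {\it Morse--Smale component}.

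For small $b$, the transition from this simple behavior to chaos is described by period-doubling renormalization.

\begin{thm}[de Carvalho, Lyubich, Martens \cite{dCLM}]\label{curve}
There exist $b_0>0$ and a real-analytic curve
\[
\cW=\{(c_\infty(b),b) : 0<b<b_0\}
\]
of infinitely renormalizable H\'enon maps, which ends at the Feigenbaum parameter $c_\infty(0)=-1.401\ldots$ of the quadratic family.
\end{thm}

We call $\cW$ the {\it Feigenbaum curve}. Let $\Pi\subset\R^2$ be a sufficiently small open one-sided neighborhood of $\cW$, taken on the zero-entropy side $c>c_\infty(b)$. We decrease $b_0$ and shrink $\Pi$ when convenient.

\begin{thm}[Lyubich, Martens \cite{LM}; see also \cite{GST}]\label{MS}
For every $\lambda\in\Pi$, the non-wandering set of $H_\lambda|_{\R^2}$ consists of finitely many periodic points. The Morse--Smale parameters form an open and dense subset of $\Pi$.
\end{thm}

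In \cite[Problem IV(4)]{LM}, Lyubich and Martens asked whether these Morse--Smale maps are hyperbolic on $\C^2$, and to what extent the topology of their real invariant manifolds determines the topology of the map on $\C^2$. Recall that a hyperbolic H\'enon map has only finitely many sinks in $\C^2$, and no neutral cycles \cite{BS}.

Infinitely many sinks are known to occur in several other situations. Newhouse \cite{N} found them near real homoclinic tangencies, where the real entropy is positive. In $\C^2$, they were obtained by Gavosto \cite{G} and Buzzard \cite{Bu}. Dujardin and Lyubich \cite{DL} related sinks and tangencies to bifurcations in holomorphic families, and Yampolsky and Yang \cite{YY} deduced that infinitely many sinks are generic among strongly dissipative golden-mean semi-Siegel H\'enon maps. Avila, Lyubich and Zhang have announced open sets of robust tangencies in the complex quadratic family. None of these results places such parameters in $\Pi$. This set has real codimension two in the complex parameter space, and its maps have no real horseshoes.

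Our starting point is the mechanism behind the non-rigidity theorems of de Carvalho, Lyubich and Martens \cite{dCLM} and Yang \cite{Y}. A deep renormalization of a H\'enon map differs from a one-dimensional system by a universal term, the {\it tilt}, whose size is a power of the Jacobian. This term becomes visible at the depth where the one-dimensional scale is equally small. We match the two scales three times: first to produce a real tangency, then to turn it into a non-real one, and finally to produce a sink together with a new tangency.

Several other ingredients are borrowed. Real tangencies on $\cW$ were discovered in \cite{LM}; we rederive them because we need to know how they unfold. The ratio of multipliers in Section \ref{sec:real} is the modulus of Palis \cite{Pa}. The rescaling at a homoclinic tangency is that of Palis and Takens \cite{PT} and Gavosto \cite{G}, and secondary tangencies in $\C^2$ were studied by Dujardin \cite{D}. The plan of collecting sinks one at a time, while keeping a secondary tangency, follows Benedicks, Martens and Palmisano \cite{BMP}. The new steps are that two real parameters can fully unfold a non-real tangency inside $\Pi$, and that this property reproduces itself in the presence of a new sink.

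A periodic point is {\it semi-Siegel} with rotation number $\theta\notin\mathbb{Q}$ if its return map is locally holomorphically conjugate to $(x,y)\mapsto(e^{2\pi i\theta}x,\nu y)$, where $|\nu|<1$. Our main result is the following.

\begin{thma}
Every neighborhood of a point of $\cW$ contains an open disk $U\subset\Pi$ of Morse--Smale parameters with the following properties.
\begin{enumerate}[label=(\roman*)]
\item For uncountably many $\lambda\in U$, the map $H_\lambda$ has infinitely many attracting cycles in $\C^2$.
\item For every Diophantine $\theta$, some $H_\lambda$ with $\lambda\in U$ has a semi-Siegel cycle with rotation number $\theta$.
\item The maps $H_\lambda$ with $\lambda\in U$ represent uncountably many topological conjugacy classes on $\C^2$.
\end{enumerate}
\end{thma}

Thus, unlike in one dimension, a H\'enon map can have the simplest possible real dynamics and still display the Newhouse phenomenon in the complex domain. We do not claim that the parameters in (i) are dense in an open set, or that they have positive measure.

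\section{Motivation}\label{sec:motivation}

This section is heuristic, and is not used in the proofs.

Write an orbit of $H_\lambda$ as a sequence satisfying $x_{n+1}=x_n^2+c-bx_{n-1}$. For small $b$, an unstable manifold is folded when it crosses the line $x_0=0$, and the tip of the fold is at
\[
x_1\approx c-bx_{-1}.
\]
Hence, the critical value of $P_c$ splits into a Cantor set of critical values, one for each backward orbit of $0$. Two backward orbits that first differ after $k$ steps give values at a distance of order $|b|^k$. The real dynamics sees only the real backward orbits, and most backward orbits are not real.

If the real sink has low period, all of these critical values lie in its basin. Near $\cW$, however, the immediate basin is smaller than the Cantor set. In suitable coordinates, a non-real critical value is then located at
\[
t+gy_0, \qquad y_0\notin\R,
\]
where $t$ is a real translation and $g$ is a real ratio of two small scales. If $t$ and $g$ can be varied independently, then this critical value moves like a complex parameter. It can be steered back to its own fold, which produces a copy of the complex quadratic family.

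The Cantor set has points at all scales. So inside this copy we see a second critical value, at a definite displacement $w$ from the first. The first can be attracted to a sink while the second lies on the Julia set. The second is then free to start the process again.

\section{Tangencies and the Tilt}\label{sec:tangencies}

Invariant manifolds are taken in $\C^2$ unless they are called real. A saddle is a periodic point with multipliers $|u|>1>|\nu|$. We use the same letter for a saddle and for its continuation to nearby complex parameters. We will need the following result of Bedford, Lyubich and Smillie \cite[Section 9]{BLS}.

\begin{thm}\label{BLS}
For any two saddles $p$ and $q$ of a H\'enon map, possibly equal, $W^u(p)$ and $W^s(q)$ have a transverse intersection other than $p$ and $q$.
\end{thm}

\subsection*{Regular tangencies}
Let $\Delta_\lambda(\zeta)$ parameterize a disk in $W^u(p)$, and let $S_\lambda$ be a submersion whose zero set is a disk in $W^s(q)$. Assume that both depend holomorphically on $\lambda$, and set $G(\zeta,\lambda):=S_\lambda(\Delta_\lambda(\zeta))$. There is a {\it quadratic tangency} at $(\zeta_0,\lambda_0)$ if
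\[
G=\partial_\zeta G=0 \qquad\text{and}\qquad \partial_\zeta^2G\neq0
\]
at this point. In this case, the critical value $T(\lambda)$ of $G(\cdot,\lambda)$ near $\zeta_0$ is holomorphic, and $dT_{\lambda_0}=\partial_\lambda G(\zeta_0,\lambda_0)$. A different choice of $\Delta$ and $S$ multiplies this linear form by a non-zero number.

\begin{defn}
A quadratic tangency is {\it regular} if $\lambda_0$ is real and $dT_{\lambda_0}$ maps $\R^2$ onto $\C$. We apply the same term to any holomorphic function $G$ with these properties. We denote by $\cT$ the set of $\lambda\in\Pi$ at which some pair of saddles has a regular tangency.
\end{defn}

Regularity means that $(\zeta_0,\lambda_0)$ is a non-degenerate zero of
\begin{equation}\label{eq:system}
(\partial_\zeta G,\,G):\C\times\R^2\to\C^2.
\end{equation}
It is preserved by real changes of the parameter. Cauchy estimates and the inverse function theorem give the following.

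\begin{lem}\label{persist}
Suppose that $G$ has a regular tangency at $(\zeta_0,\lambda_0)$, and that holomorphic functions $G_n$ converge uniformly to $G$ near this point in $\C\times\C^2$. Then for large $n$, the function $G_n$ has a regular tangency at a point that tends to $(\zeta_0,\lambda_0)$.
\end{lem}

\subsection*{Passing near a saddle}
Let $p$ be a saddle of $H_{\lambda_0}$, let $f$ be its return map, and let $u=u(\lambda)$ and $\nu=\nu(\lambda)$ be its multipliers. The estimates below are uniform for $\lambda$ in a complex neighborhood of $\lambda_0$, and $\rho<1$ denotes a constant.

\begin{lem}\label{cross}
There are coordinates $(x,y)\in\D^2$ near $p$, holomorphic in $\lambda$, with $W^u_{\rm loc}(p)=\{y=0\}$ and $W^s_{\rm loc}(p)=\{x=0\}$, such that the following holds. For $X,Y\in\D$ and $n\geq1$, a unique orbit segment of $f$ of length $n$ in $\D^2$ leads from $\{y=Y\}$ to $\{x=X\}$. Its endpoints $(\xi_n,Y)$ and $(X,\eta_n)$ are holomorphic in $(X,Y,\lambda)$, and
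\[
\xi_n=u^{-n}X(1+O(\rho^n)), \qquad \eta_n=\nu^nY(1+O(\rho^n)).
\]
If $X\ne0$, then $|x|$ strictly increases along the segment. If $p$ and $\lambda_0$ are real, the coordinates can be chosen real.
\end{lem}

\begin{proof}
Straighten the local invariant manifolds, and linearize $f$ on each of them. Then $f=(uxR_1,\nu yR_2)$, where $R_1(x,0)=R_2(0,y)=1$. Replace $x$ and $y$ by
\[
x\prod_{i\geq0}R_1(0,\nu^iy) \qquad\text{and}\qquad y\prod_{i\geq1}R_2(u^{-i}x,0)^{-1}.
\]
In the new coordinates, both factors equal $1$ on both axes, so that $R_1,R_2=1+O(xy)$. After a dilation, $f$ is $C^1$-close to its linear part on $\D^2$. The graph transform now gives the existence and uniqueness of the segment $(x_i,y_i)$, and its holomorphic dependence. For some $\rho_0<1$, we have $|x_i|\leq\rho_0^{n-i}$ and $|y_i|\leq\rho_0^i$. Hence, the products of $R_1$ and of $R_2$ along the segment are $1+O(n\rho_0^n)$.
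\end{proof}

\begin{cor}[Tilt]\label{tilt}
Suppose that a disk in an unstable manifold crosses $W^s_{\rm loc}(p)$ transversally at $(0,y_0(\lambda))$, where $y_0\neq0$. For large $k$, its image under $f^k$ contains a graph
\[
y=\mathsf{y}_k(x,\lambda)=\nu^k(y_0+O(\rho^k)), \qquad x\in\D.
\]
Likewise, suppose that a disk in a stable manifold crosses $W^u_{\rm loc}(p)$ transversally at $(x_0(\lambda),0)$, where $x_0\neq0$. For large $n$, its image under $f^{-n}$ contains a graph
\[
x=\mathsf{x}_n(y,\lambda)=u^{-n}(x_0+O(\rho^n)), \qquad y\in\D.
\]
\end{cor}

\begin{proof}
Write the first disk as $y=h(x)$. The equation $Y=h(\xi_k(X,Y))$ has a unique solution $Y=y_0+O(\rho^k)$. Substitute it into $\eta_k$. The second statement is symmetric.
\end{proof}

Consider a quadratic tangency between $W^u(p)$ and $W^s(q)$ at $\lambda_0$. Choose points $(x^-,0)\in W^u_{\rm loc}(p)$ and $(0,y^+)\in W^s_{\rm loc}(q)$ on its orbit, such that $H^N_{\lambda_0}$ sends the first to the second. In the coordinates of Lemma \ref{cross} at $p$ and $q$, write
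\begin{equation}\label{eq:global}
H_\lambda^N(x,y)=(G(x,y,\lambda),\,K(x,y,\lambda)).
\end{equation}
The tangency is described by $G(x,0,\lambda)$. At $(x^-,0,\lambda_0)$, we set
\[
d:=\tfrac12\partial_x^2G, \qquad \kappa:=\partial_yG, \qquad \ell:=\partial_\lambda G.
\]
We have $d\neq0$. Since $\partial_xG=0$ and $H^N_{\lambda_0}$ is invertible, we also have $\kappa\neq0$. The tangencies between a graph $\mathsf{y}_k$ at $p$ and a graph $\mathsf{x}_n$ at $q$ are described by
\begin{equation}\label{eq:secondary}
G_{k,n}(x,\lambda):=G(x,\mathsf{y}_k,\lambda)-\mathsf{x}_n\big(K(x,\mathsf{y}_k,\lambda),\lambda\big).
\end{equation}

\begin{cor}\label{convert}
Let $\lambda_0\in\cT$, and let $p'$ be any saddle of $H_{\lambda_0}$. Then $\lambda_0$ is a limit of real parameters at which $p'$ has a regular homoclinic tangency.
\end{cor}

\begin{proof}
By Theorem \ref{BLS}, we may take $\mathsf{y}_k$ in $W^u(p')$ and $\mathsf{x}_n$ in $W^s(p')$. As $k,n\to\infty$, the functions $G_{k,n}$ converge to $G(x,0,\lambda)$. Apply Lemma \ref{persist}.
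\end{proof}

\section{Real Tangencies near the Feigenbaum Curve}\label{sec:real}

Let $f_*$ be the Feigenbaum fixed point, normalized to be even with $f_*(0)=1$, and let $\sigma=-f_*(1)$. Denote its orientation-reversing fixed point by $\alpha_*>\sigma$, and its orientation-preserving fixed point by $\beta_*=-\alpha_*/\sigma$. Let $z_*>0$ be defined by $f_*(z_*)=0$.

For $\lambda\in\cW$, let $F_k(x,y)=(\varphi_k(x,y),x)$ be the $k$th renormalization of $H_\lambda$. It is real-analytically conjugate to a restriction of $H_\lambda^{2^k}$. As in \cite[Section 3]{dCLM}, we take its domain large enough to contain the orientation-preserving saddle, over the symmetric interval $[\beta_*,-\beta_*]$. Let $\tau_k$ be the tip of $F_k$, and let $\Psi^n_k$ be the change of coordinates such that
\[
\Psi^n_k\circ F_n=F_k^{2^m}\circ\Psi^n_k \qquad\text{and}\qquad \Psi^n_k(\tau_n)=\tau_k, \qquad m:=n-k.
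\]
These objects depend continuously on $\lambda\in\cW$. Write $b_k:=b^{2^k}$. The following is shown in \cite[Sections 4, 5 and 7]{dCLM}.

\begin{thm}[Universality]\label{universality}
The following statements hold locally uniformly on $\cW$.
\begin{enumerate}[label=(\roman*)]
\item On a fixed complex domain, we have $\varphi_k\to f_*(x)$ and $\partial_y\varphi_k=-b_kA(x)(1+o(1))$, where $A$ is a universal function that is positive on the real axis. Moreover, $\tau_k\to(1,0)$.
\item In coordinates centered at $\tau_n$ and $\tau_k$, we have
\[
\Psi^n_k(x,y)=\big(\sigma^{2m}V(x,y)+t(-\sigma)^my,\ \gamma(-\sigma)^my\big),
\]
where $t=O(b_k)$ and $V$ is bounded in $C^2$. As $k,m\to\infty$, we have $\gamma\to1$, the derivatives $\partial_yV$ and $\partial_y^2V$ tend to $0$, and $V$ converges to a universal increasing diffeomorphism $v(x)$ with $v(0)=0$.
\item On the Cantor attractor of $F_n$, we have $\|D(F_k^j\circ\Psi^n_k)\|=O(\sigma^m)$ for $0\leq j<2^m$.
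\end{enumerate}
\end{thm}

For large $k$, the map $F_k$ has real saddles $p_k$ and $q_k$ near $(\beta_*,\beta_*)$ and $(\alpha_*,\alpha_*)$. We identify them with periodic points of $H_\lambda$, so that $p_{k+1}=q_k$. The unstable multiplier of $q_k$ under $H_\lambda^{2^k}$ is negative. In particular, $q_k$ has period exactly $2^k$.

Compact pieces of the invariant manifolds of these saddles converge smoothly to those of the degenerate map $(f_*(x),x)$. The latter lie on the parabola $x=f_*(y)$ and on vertical lines. Since $f_*$ maps $[\beta_*,0]$ monotonically onto $[\beta_*,1]$, we obtain the following for large $k$.
\begin{enumerate}[label=(\alph*)]
\item $W^u(p_k)$ contains a real graph $y=Y_k(x)$ over a fixed neighborhood of $0$. These graphs converge to the negative branch of $f_*^{-1}$, so $Y_k(0)\to-z_*$.
\item $W^u(p_k)$ and $W^s(q_k)$ have a real transverse intersection. By the inclination lemma, so do $W^u(q_k)$ and $W^s(q_j)$ for every $j>k$.
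\item $W^s(q_k)$ contains a real graph over the $y$-axis that converges to the line $x=x_+$. Here $x_+\in(1,-\beta_*)$ is defined by $f_*(x_+)=-\alpha_*$.
\end{enumerate}

\begin{prop}\label{crossing}
Every arc of $\cW$ contains a point $\lambda_*$ at which $W^u(p_k)$ and $W^s(q_n)$ have a real quadratic tangency, and at which $T|_{\cW}$ changes sign. The indices $k<n$ can be taken arbitrarily large.
\end{prop}

\begin{proof}
Let $w_k:=F_k^{-1}(\tau_k)$. This point lies in the image of the renormalization box around the tip, so its second coordinate is positive. Hence, $w_k\to(0,z_*)$. We first claim that
\begin{equation}\label{eq:vertex}
\partial_x\varphi_k(w_k)=O(b_k).
\end{equation}
Let $\omega=(\omega_1,\omega_2)$ be the $x$-derivative of $F_k^{2^m-1}\circ\Psi^n_k$ at $w_n$. By Theorem \ref{universality}(iii), $\omega=O(\sigma^m)$. Differentiating $\Psi^n_k\circ F_n=F_k^{2^m}\circ\Psi_k^n$ at $w_n$ gives
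\[
\partial_x\varphi_k(w_k)\,\omega_1+\partial_y\varphi_k(w_k)\,\omega_2=O(\sigma^{2m}+b_k\sigma^m), \qquad \omega_1=\gamma(-\sigma)^m.
\]
Dividing by $\omega_1$ and letting $m\to\infty$, we get \eqref{eq:vertex}.

The image under $F_k$ of the graph in (a) is the curve $x=\varphi_k(y,Y_k(y))$. In coordinates centered at $\tau_k=F_k(w_k)$, write it as $x=U_k(y)$. By Theorem \ref{universality}(i), Cauchy estimates and \eqref{eq:vertex}, we have
\[
U_k(0)=2z_*A(0)\,b_k(1+o(1)), \qquad U_k'(0)=O(b_k),
\]
and $U_k''(y)\to f_*''(0)<0$ as $k\to\infty$ and $y\to0$.

Now take the graph in (c) for $F_n$, and write its image under $\Psi^n_k$ as $x=L(y)$. Suppose that $k\to\infty$, and that $b_k\sigma^{-2m}$ stays bounded away from $0$ and $\infty$. Put $y=\gamma(-\sigma)^m\hat y$. By Theorem \ref{universality}(ii), we have
\begin{equation}\label{eq:parabola}
\sigma^{-2m}(U_k-L)=\tfrac12f_*''(0)\,\hat y^2+2z_*A(0)\,b_k\sigma^{-2m}-v(x_+-1)+o(1)
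\end{equation}
in the $C^2$ topology on $|\hat y|\leq1/2$. This function has a unique critical point, which is non-degenerate. Note that $v(x_+-1)>0$.

Fix an interior point $(c_\infty(b'),b')$ of the arc. Choose $m$ so that $(b')^{2^k}\sigma^{-2m}\in[\sigma^2,1]$. Let $b$ range over the interval $|\log(b/b')|\leq C2^{-k}$, where $C$ is a large constant. Then $b_k\sigma^{-2m}$ varies by the factors $e^{\pm C}$, so the critical value of \eqref{eq:parabola} has opposite signs at the two ends. Near each of its zeros, this critical value has the sign of the analytic function $\pm T|_{\cW}$. Hence, its zeros are isolated, and it changes sign at one of them.
\end{proof}

For saddles $p$ and $q$, consider the {\it Palis modulus}
\[
I_{p,q}(\lambda):=\frac{\log|\nu_p(\lambda)|}{\log|u_q(\lambda)|}<0.
\]

\begin{prop}\label{wall}
Every neighborhood of a point of $\cW$ contains a parameter $\lambda_1\in\Pi$ at which two real saddles $p$ and $q'$ have a real quadratic tangency such that $dT\neq0$, and $I_{p,q'}$ has non-zero derivative along the real curve $\{T=0\}$.
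\end{prop}

\begin{proof}
Take $\lambda_*$, $p:=p_k$ and $q:=q_n$ from Proposition \ref{crossing}. Since $T$ changes sign along $\cW$, it also changes sign along nearby curves in $\Pi$. By the curve selection lemma, there is an analytic arc $\Gamma:[0,1]\to\{T=0\}$ with $\Gamma(0)=\lambda_*$ and $\Gamma((0,1])\subset\Pi$. We take it so short that $p$ persists as a saddle along it.

We claim that for some $j>n$, the function $I_{p,q_j}\circ\Gamma$ is not constant near $0$. Otherwise, for each $j>n$, there is $C_j>0$ such that
\[
|u_{q_j}|=|\nu_p|^{-C_j}
\]
on $\Gamma$ near $\lambda_*$. By analyticity, this identity holds for as long as $q_j$ can be continued along $\Gamma$ as a real saddle. It keeps $|u_{q_j}|$ away from $1$, while the other multiplier has modulus less than $b$. Since periodic points stay in a bounded set, $q_j$ continues along all of $\Gamma$. Its multiplier stays negative, so its period stays equal to $2^j$. Thus, $H_{\Gamma(1)}$ has infinitely many real cycles, which contradicts Theorem \ref{MS}.

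Let $q':=q_j$ be given by the claim. Choose $\lambda_2\in\Gamma\cap\Pi$ so close to $\lambda_*$ that the intersection of $W^u(q)$ and $W^s(q')$ given by (b) persists. By avoiding a discrete set of points, we may assume that there are real-analytic coordinates $(\tau,s)$ centered at $\lambda_2$ in which
\[
T=\tau^rE(\tau,s), \qquad r\geq1, \qquad E(0,0)\neq0, \qquad \partial_sI_{p,q'}(0,0)\neq0.
\]

Write $u:=u_q<-1$. By Corollary \ref{tilt}, $W^s(q')$ contains real graphs $\mathsf{x}_i=u^{-i}(x_1+O(\rho^i))$ at $q$, where $x_1\neq0$. Their quadratic tangencies with $W^u(p)$ are the zeros of
\[
T_i=\tau^rE-u^{-i}(x_1+o(1)),
\]
where the error is holomorphic, and uniformly small in a complex neighborhood of $\lambda_2$. Choose the parity of $i$ so that $u^{-i}x_1$ has the sign of $E$. Then $T_i$ has a real zero $(\tau_i,0)$ with $\tau_i\asymp|u(\lambda_2)|^{-i/r}$. At this point, we have
\[
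|\partial_\tau T_i|\asymp\tau_i^{r-1} \qquad\text{and}\qquad \partial_sT_i=O(i\tau_i^r).
\]
Hence, $dT_i\neq0$, and the tangent line to $\{T_i=0\}$ converges to the $s$-axis. For large $i$, the parameter $\lambda_1:=(\tau_i,0)$ has the required properties.
\end{proof}

\section{Non-real Tangencies}\label{sec:nonreal}

A real tangency is never regular, since its function $T$ is real on $\R^2$. We now use the variation of the Palis modulus to supply the missing direction.

\begin{thm}\label{start}
The closure of $\cT$ contains $\cW$.
\end{thm}

\begin{proof}
Let $\lambda_1$, $p$ and $q'$ be as in Proposition \ref{wall}. It suffices to show that $\lambda_1$ is a limit of points of $\cT$. Write $\nu:=\nu_p$ and $u:=u_{q'}$, and put the tangency in the form \eqref{eq:global} using real coordinates. Then $d$ and $\kappa$ are real.

By Theorem \ref{BLS}, $H_{\lambda_1}$ has transverse homoclinic points $(0,y_0)\in W^s_{\rm loc}(p)$ and $(x_0,0)\in W^u_{\rm loc}(q')$. Neither of them is real, since a real transverse homoclinic point would give infinitely many real cycles. The point $(0,\bar y_0)$ is also a transverse homoclinic point. So we may assume that
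\begin{equation}\label{eq:sign}
\kappa\,\operatorname{Im}y_0 \quad\text{and}\quad \operatorname{Im}x_0 \quad\text{are non-zero and have the same sign.}
\end{equation}
Form the function $G_{k,n}$ in \eqref{eq:secondary} from these two points.

Choose real-analytic coordinates $(t,s)$ centered at $\lambda_1$ with $t=T$. Set
\[
\Lambda(s):=\log|u(0,s)| \qquad\text{and}\qquad I(s):=I_{p,q'}(0,s).
\]
We extend the coordinates and these two functions holomorphically. By assumption, $I'(0)\neq0$. For even $k$, let $n$ be an even integer with $|n+kI(0)|\leq1$. Pass to a subsequence along which $n+kI(0)$ converges to some $r_0$.

Let $x_c(\lambda)$ be the critical point of $G(\cdot,0,\lambda)$. Introduce the variables $(\hat x,\hat t,\hat s)$ by
\[
s=\hat s/k, \qquad t=e^{-n\Lambda(s)}\,\hat t, \qquad x=x_c(\lambda)+e^{-n\Lambda(s)/2}\,\hat x.
\]
This is a real change of the parameter. When the new variables are bounded, $t$ is exponentially small in $k$. Hence,
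\[
e^{n\Lambda(s)}u(\lambda)^{-n}\to1
\]
and
\[
e^{n\Lambda(s)}\nu(\lambda)^k=e^{\Lambda(s)(n+kI(s))}(1+o(1))\to g(\hat s):=e^{\Lambda(0)(r_0+I'(0)\hat s)}.
\]
Expanding $G$ at $(x_c(\lambda),0)$ and using Corollary \ref{tilt}, we obtain
\[
e^{n\Lambda(s)}G_{k,n}\to d\hat x^2+\hat t+\kappa\,g(\hat s)\,y_0-x_0
\]
locally uniformly on $\C^3$. The function $g$ maps $\R$ diffeomorphically onto $(0,\infty)$. By \eqref{eq:sign}, there is a real $\hat s$ for which $\kappa g(\hat s)y_0-x_0$ is real. Hence, the limit has a quadratic tangency at $\hat x=0$ for some real $(\hat t,\hat s)$. Its derivatives in $\hat t$ and $\hat s$ are $1$ and a non-zero real multiple of $y_0$, so the tangency is regular. Lemma \ref{persist} completes the proof.
\end{proof}

\section{Renormalization at a Regular Tangency}\label{sec:renorm}

For $\lambda\in\Pi$, let $\mathbf{p}$ be the fixed point of $H_\lambda$ with negative multipliers. At $(c_\infty(0),0)$, its unstable multiplier is approximately $-1.57$. So we may assume that throughout $\Pi$,
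\begin{equation}\label{eq:dissipation}
-2<u<-1, \qquad \nu=b/u<0, \qquad |\nu u^2|<1.
\end{equation}
In this section, $\lambda_0\in\Pi$ is a parameter at which $\mathbf{p}$ has a regular homoclinic tangency, written in the form \eqref{eq:global}. The symbols $u$ and $\nu$ denote the multipliers at $\lambda_0$.

\begin{thm}\label{renorm}
There exist real parameters $\lambda_n\to\lambda_0$ and points $x_n\to x^-$ such that the following holds in the variables
\[
x=x_n+\frac{u^{-n}}{d}\,\hat x, \qquad y=\frac{u^{-2n}}{d\kappa}\,\hat y, \qquad \lambda=\lambda_n+u^{-2n}\hat\lambda.
\]
\begin{enumerate}[label=(\roman*)]
\item The maps $H_\lambda^{N+n}$ converge, locally uniformly in $(\hat x,\hat y,\hat\lambda)\in\C^4$, to
\[
\mathbf{P}_a(\hat x,\hat y):=(\hat x^2+\hat y+a,\ 0), \qquad a=a(\hat\lambda):=d\,\ell(\hat\lambda).
\]
Fixed points of these maps in a given bounded region have period greater than $n$ under $H_\lambda$, if $n$ is large.
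\item Let $(0,y_0)$ be a transverse homoclinic point of $\mathbf{p}$ at $\lambda_0$. If $k,n\to\infty$ and $d\kappa y_0u^{2n}\nu^k\to w\neq0$, then the graphs $\mathsf{y}_k\subset W^u(\mathbf{p})$ converge locally uniformly to the line $\hat y=w$.
\end{enumerate}
\end{thm}

Note that $\lambda$ is real exactly when $\hat\lambda$ is real, and that $a:\R^2\to\C$ is an isomorphism.

\begin{proof}
Define
\[
E_n(x,y,X,\lambda):=G(x,y,\lambda)-\xi_n\big(X,K(x,y,\lambda),\lambda\big).
\]
If $E_n=0$, then $H_\lambda^{N+n}(x,y)=(X,\eta_n(X,K,\lambda))$ by Lemma \ref{cross}. On a fixed polydisk around $(x^-,0,x^-,\lambda_0)$, the difference $E_n-G$ is exponentially small. Hence, the system
\[
\partial_xE_n(x,0,X,\lambda)\big|_{X=x}=0, \qquad E_n(x,0,x,\lambda)=0
\]
is an exponentially small $C^1$ perturbation of \eqref{eq:system}. It has a solution $(x_n,\lambda_n)\in\C\times\R^2$ that is exponentially close to $(x^-,\lambda_0)$. In particular, for bounded $\hat\lambda$ and $k=O(n)$, we have
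\begin{equation}\label{eq:frozen}
u(\lambda)^n/u^n\to1 \qquad\text{and}\qquad \nu(\lambda)^k/\nu^k\to1.
\end{equation}

At the point $(x_n,0,x_n,\lambda_n)$, both $E_n$ and $\partial_xE_n$ vanish, and
\[
\tfrac12\partial_x^2E_n\to d, \qquad \partial_yE_n\to\kappa, \qquad \partial_\lambda E_n\to\ell, \qquad u^n\partial_XE_n\to-1.
\]
Moreover, $\partial_X^2E_n$ and $\partial_x\partial_XE_n$ tend to $0$. Put $X=x_n+u^{-n}\hat X/d$. By Taylor's formula,
\[
du^{2n}E_n\to\hat x^2+\hat y+a-\hat X
\]
locally uniformly. So $E_n=0$ has a holomorphic solution $\hat X$ that converges to $\hat x^2+\hat y+a$. By \eqref{eq:dissipation}, the rescaled second coordinate $d\kappa u^{2n}\eta_n$ tends to $0$. The bound on the period holds because $|x|$ strictly increases during the $n$ iterates near $\mathbf{p}$. This proves (i).

Under the assumption of (ii), we have $k=O(n)$. The statement follows from Corollary \ref{tilt} and \eqref{eq:frozen}.
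\end{proof}

The line $\hat y=w$ is folded by $\mathbf{P}_a$ at the point $a+w$. This is the second critical value mentioned in Section \ref{sec:motivation}.

\begin{defn}
A pair $(a_0,w)\in\C^2$ is {\it admissible} if there exist $j\geq0$ and a repelling fixed point $\beta(a)$ of $P_a$, defined for $a$ near $a_0$, such that
\[
Q(a):=P_a^j(a+w)-\beta(a)
\]
has a simple zero at $a_0$, and $(P_{a_0}^j)'(a_0+w)\neq0$.
\end{defn}

\begin{prop}\label{secondary}
Let $(a_0,w)$ be admissible. Suppose either that $w=0$, or that $w$ is a limit as in Theorem \ref{renorm}(ii). Then for all large $n$ (in the second case, along the given sequence), the set $\cT$ contains a point
\[
\lambda_n+u^{-2n}\big(\hat\lambda_0+o(1)\big), \qquad\text{where } \hat\lambda_0\in\R^2 \text{ and } a(\hat\lambda_0)=a_0.
\]
\end{prop}

\begin{proof}
In both cases, $W^u(\mathbf{p})$ contains graphs that converge to the line $\hat y=w$. For $w=0$, we use $W^u_{\rm loc}(\mathbf{p})$ itself.

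The fixed point $(\beta,0)$ of $\mathbf{P}_a$ has multipliers $2\beta$ and $0$, and its local stable manifold is the zero set of $\hat x^2+\hat y-\beta^2$. Hence, $H_\lambda^{N+n}$ has a nearby saddle. Its local stable manifold converges to this curve, uniformly for $\hat\lambda$ in a complex neighborhood of $\hat\lambda_0$.

Apply $j+1$ iterates of $H_\lambda^{N+n}$ to the above graphs. The functions describing the tangencies of the images with this stable manifold converge to
\[
\big(P_a^j(\hat x^2+a+w)\big)^2-\beta(a)^2.
\]
At $(0,\hat\lambda_0)$, this function and its $\hat x$-derivative vanish. Its second $\hat x$-derivative is $4\beta\,(P^j_{a_0})'(a_0+w)\neq0$. Its $\hat\lambda$-derivative is the linear form $2\beta\,Q'(a_0)\,a(\cdot)$. So the tangency is regular, and Lemma \ref{persist} applies.
\end{proof}

\begin{lem}\label{admissible}
\begin{enumerate}[label=(\roman*)]
\item There are non-collinear points $a_1,a_2,a_3\in\C$ such that each pair $(a_i,0)$ is admissible.
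\item There exists $\epsilon>0$ with the following property. If $\operatorname{Re}w\geq0$ and $e^{-\epsilon}\leq|w|\leq e^\epsilon$, then $(a_0,w)$ is admissible for some $|a_0|<1/4$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Take $a_1=-2$, $\beta=2$ and $j=1$. Then $Q'(a_1)=-8/3$ and $P_{a_1}'(a_1)=-4$.

Next, use $\beta\neq1/2$ as a local parameter, so that $a=\beta-\beta^2$. We have
\[
P_a(a)+\beta=\beta(\beta^3-2\beta^2+2) \quad\text{and}\quad P_a^2(a)-\beta=(P_a(a)+\beta)(P_a(a)-\beta).
\]
The cubic has discriminant $-44$, so it has two simple non-real roots. They satisfy $|\beta|>1/2$, and give admissible pairs $(a_2,0)$ and $(a_3,0)$ with $j=2$ and $a_3=\bar a_2$. The critical orbit of $P_{a_2}$ is bounded, so $|a_2|\leq2$. If $a_2$ were real, we would have $a_2\leq1/4$, and both fixed points would be real. Thus, $a_2$ is not real and $\operatorname{Re}a_2>-2$. The three points are therefore not collinear.

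(ii) By the implicit function theorem, the set of $w$ that have the stated property is open. So by compactness, it suffices to consider $|w|=1$ with $\operatorname{Re}w\geq0$.

For $|a|<1/4$, the Julia set of $P_a$ is the image of the unit circle under a holomorphic motion $h_a$ with $h_a(z^2)=h_a(z)^2+a$. The derivative $\dot h:=\partial_ah_a|_{a=0}$ is bounded, and satisfies
\[
\dot h(z^2)=2z\dot h(z)+1.
\]
It follows that $|\dot h|\leq1$. Since $|2w+1|>1$, we get $\dot h(w)\neq1$. Hence, the function $a\mapsto a+w-h_a(w)$ has a simple zero at $0$.

Let $z$ be a $2^j$th root of unity close to $w$. By Hurwitz's theorem, $a+w-h_a(z)$ has a simple zero $a_0$ close to $0$. The point $P_a^j(h_a(z))=h_a(1)$ is a repelling fixed point $\beta(a)$. Moreover, $(P_a^j)'(h_a(z))\neq0$, because the Julia set does not contain $0$. Thus, $(a_0,w)$ is admissible.
\end{proof}

\section{Non-hyperbolicity}\label{sec:nonhyp}

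Let $\epsilon$ be as in Lemma \ref{admissible}. Denote by $\Sigma\subset\Pi$ the set of $\lambda$ such that either $\lambda$ is not Morse--Smale, or $I_{\mathbf{p},\mathbf{p}}(\lambda)$ is a rational number with denominator at most $1/\epsilon$.

\begin{lem}\label{thin}
The set $\Sigma$ is closed in $\Pi$, and is contained in a countable union of compact embedded $C^1$ arcs.
\end{lem}

\begin{proof}
Closedness follows from Theorem \ref{MS} and the continuity of $I_{\mathbf{p},\mathbf{p}}$. The pair $(u,b)$ is a local coordinate on $\Pi$, and $I_{\mathbf{p},\mathbf{p}}=\log b/\log|u|-1$. Hence, the level sets of this function are analytic curves.

By Theorem \ref{MS}, a parameter in $\Pi$ that is not Morse--Smale has a real periodic point with multiplier $\pm1$, or a real tangency between two saddles. Fix the periods, a compact set of parameters, and compact pieces of the invariant manifolds. Then each of these conditions defines a compact subanalytic set, and countably many such sets account for all cases. They have empty interior, because Morse--Smale parameters are dense. So each of them is a finite union of points and analytic arcs \cite{BM}.
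\end{proof}

\begin{prop}\label{escape}
The set $\cT$ has no isolated points, and $\cT\setminus\Sigma$ is dense in $\cT$.
\end{prop}

\begin{proof}
Let $O\subset\Pi$ be an open set that meets $\cT$. By Corollary \ref{convert}, it contains a parameter $\lambda_0$ as in Section \ref{sec:renorm}. By Proposition \ref{secondary} and Lemma \ref{admissible}(i), there are triples of points of $\cT$ that converge to $\lambda_0$, and whose shapes converge to a non-degenerate triangle. On the other hand, the secants of a $C^1$ arc near a given point converge to its tangent line. Hence, $\cT\cap O$ is infinite, and is not contained in any compact embedded $C^1$ arc.

Suppose that $\cT\cap O\subset\Sigma$. Then $\overline{\cT}\cap O\subset\Sigma$. By Lemma \ref{thin} and Baire's theorem, a non-empty relatively open subset of $\overline{\cT}\cap O$ lies in a single arc. This contradicts the previous paragraph.
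\end{proof}

\begin{thm}\label{sink}
Let $\lambda'\in\cT\setminus\Sigma$ and $m\in\mathbb{N}$. Then $\lambda'$ is a limit of parameters in $\cT$ that have a sink of period greater than $m$.
\end{thm}

\begin{proof}
Since $\Sigma$ is closed, Corollary \ref{convert} allows us to replace $\lambda'$ by a parameter $\lambda_0\notin\Sigma$ as in Section \ref{sec:renorm}. By Theorem \ref{BLS}, there is a transverse homoclinic point $(0,y_0)$ of $\mathbf{p}$. Set
\[
w_{k,n}:=d\kappa y_0u^{2n}\nu^k.
\]
Since $\nu<0$, we can fix the parity of $k$ so that $\operatorname{Re}w_{k,n}\geq0$. The argument of $w_{k,n}$ is then constant, and
\[
\log|w_{k,n}|=\text{const}+2\log|u|\cdot\big(n+\lfloor k/2\rfloor\,I_{\mathbf{p},\mathbf{p}}(\lambda_0)\big).
\]
Consider the limit points of these numbers as $k,n\to\infty$. If the modulus $I_{\mathbf{p},\mathbf{p}}(\lambda_0)$ is irrational, they fill $\R$. If it is rational with denominator $r$, they form an arithmetic progression with step $2\log|u|/r$. This step is less than $2\epsilon$, because $r>1/\epsilon$ and $|u|<2$. In either case, there is a sequence along which $w_{k,n}\to w$, where $\operatorname{Re}w\geq0$ and $e^{-\epsilon}\leq|w|\leq e^\epsilon$.

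By Lemma \ref{admissible}(ii), there is an admissible pair $(a_0,w)$ with $|a_0|<1/4$. Proposition \ref{secondary} gives parameters in $\cT$ that tend to $\lambda_0$, and at which the rescaled maps $H_\lambda^{N+n}$ converge to $\mathbf{P}_{a_0}$. This limit has an attracting fixed point. By Theorem \ref{renorm}(i), these parameters have a sink of period greater than $n$.
\end{proof}

\begin{proof}[Proof of the Non-hyperbolicity Theorem]
By Theorem \ref{start} and Proposition \ref{escape}, the given neighborhood contains a point of $\cT\setminus\Sigma$. Let $U\subset\Pi\setminus\Sigma$ be a small disk around this point. Every parameter in $U$ is Morse--Smale.

(i) The set $Z:=\overline{\cT}\cap U$ is non-empty and locally compact, and has no isolated points. The parameters in $Z$ with a sink of period greater than $m$ form an open subset of $Z$. This subset is dense by Theorem \ref{sink}. By Baire's theorem, the parameters with infinitely many sinks are residual in $Z$, and hence uncountable.

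(ii) By Corollary \ref{convert}, $U$ contains a parameter $\lambda_0$ as in Section \ref{sec:renorm}. Let $\mu=e^{2\pi i\theta}$ and $a_0=\mu/2-\mu^2/4$. Then $\mathbf{P}_{a_0}$ has a fixed point with multipliers $\mu$ and $0$. Since $\mu\neq1$, the first multiplier is a local coordinate on the $a$-plane near $a_0$. Hence, it is also a local coordinate on the real $\hat\lambda$-plane.

By Theorem \ref{renorm}(i) and the inverse function theorem, for large $n$ there is a real $\lambda\in U$ at which $H_\lambda^{N+n}$ has a fixed point with multiplier exactly $\mu$. Its period exceeds $n$ and divides $N+n$, so it equals $N+n$. The other multiplier has modulus $b^{N+n}<1$. As $\theta$ is Diophantine, this point is semi-Siegel by Siegel's theorem (see \cite{MNTU}).

(iii) Near a semi-Siegel point, the minimal sets of the return map other than the point itself are circles. On each of them, the return map is conjugate to the rotation by $\theta$. So the local topological dynamics determines $\theta$ up to sign. A H\'enon map has only countably many periodic points. Hence, a single conjugacy class accounts for only countably many of the rotation numbers in (ii).
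\end{proof}

\begin{thebibliography}{MNTU}

\bibitem[BLS]{BLS} E. Bedford, M. Lyubich, J. Smillie, {\it Polynomial diffeomorphisms of $\C^2$. IV: The measure of maximal entropy and laminar currents}, Invent. Math. 112 (1993), 77--125.

\bibitem[BS]{BS} E. Bedford, J. Smillie, {\it Polynomial diffeomorphisms of $\C^2$: currents, equilibrium measure and hyperbolicity}, Invent. Math. 103 (1991), 69--99.

\bibitem[BMP]{BMP} M. Benedicks, M. Martens, L. Palmisano, {\it Newhouse laminations}, preprint (2018).

\bibitem[BM]{BM} E. Bierstone, P. Milman, {\it Semianalytic and subanalytic sets}, Publ. Math. IH\'ES 67 (1988), 5--42.

\bibitem[Bu]{Bu} G. Buzzard, {\it Infinitely many periodic attractors for holomorphic maps of 2 variables}, Ann. of Math. 145 (1997), 389--417.

\bibitem[dCLM]{dCLM} A. de Carvalho, M. Lyubich, M. Martens, {\it Renormalization in the H\'enon family, I: Universality but non-rigidity}, J. Stat. Phys. 121 (2005), 611--669.

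\bibitem[D]{D} R. Dujardin, {\it Degenerate homoclinic bifurcations in complex dimension 2}, arXiv:2306.08160.

\bibitem[DL]{DL} R. Dujardin, M. Lyubich, {\it Stability and bifurcations for dissipative polynomial automorphisms of $\C^2$}, Invent. Math. 200 (2015), 439--511.

\bibitem[GST]{GST} J.-M. Gambaudo, S. van Strien, C. Tresser, {\it H\'enon-like maps with strange attractors: there exist $C^\infty$ Kupka--Smale diffeomorphisms on $S^2$ with neither sinks nor sources}, Nonlinearity 2 (1989), 287--304.

\bibitem[G]{G} E. Gavosto, {\it Attracting basins in $\mathbb{P}^2$}, J. Geom. Anal. 8 (1998), 433--440.

\bibitem[LM]{LM} M. Lyubich, M. Martens, {\it Renormalization in the H\'enon family, II: The heteroclinic web}, Invent. Math. 186 (2011), 115--189; arXiv:0804.0780.

\bibitem[MNTU]{MNTU} S. Morosawa, Y. Nishimura, M. Taniguchi, T. Ueda, {\it Holomorphic dynamics}, Cambridge University Press, 2000.

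\bibitem[N]{N} S. Newhouse, {\it The abundance of wild hyperbolic sets and non-smooth stable sets for diffeomorphisms}, Publ. Math. IH\'ES 50 (1979), 101--151.

\bibitem[Pa]{Pa} J. Palis, {\it A differentiable invariant of topological conjugacies and moduli of stability}, Ast\'erisque 51 (1978), 335--346.

\bibitem[PT]{PT} J. Palis, F. Takens, {\it Hyperbolicity and sensitive chaotic dynamics at homoclinic bifurcations}, Cambridge University Press, 1993.

\bibitem[YY]{YY} M. Yampolsky, J. Yang, {\it Structural instability of semi-Siegel H\'enon maps}, Adv. Math. 389 (2021).

\bibitem[Y]{Y} J. Yang, {\it Renormalization in the golden-mean semi-Siegel H\'enon family: universality and non-rigidity}, arXiv:1707.04997.

\end{thebibliography}

\end{document}
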